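\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\HH}{{\mathbb{H}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\PSL}{{\mathrm{PSL}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\V}{{\mathcal{V}}}
\newcommand{\M}{{\mathcal{M}}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\def\co{\colon\thinspace}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{The distribution of cusp volumes and Margulis numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

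\begin{abstract}
We determine the limit points, of every order, of the set of maximal
cusp volumes of finite volume hyperbolic 3--manifolds. The answer
changes at Agol's constant $R$, the infimal cusp volume of a manifold
of infinite volume. Below $R$, the limit points of order $k$ are
exactly the cusp volumes of manifolds with more than $k$ cusps. Above
$R$, the cusp volumes of one--cusped manifolds are dense. Hence the
third derived set is precisely $[R,\infty)$. We also show that the
third derived set of the set of optimal Margulis numbers of closed
hyperbolic 3--manifolds is a half line.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

By work of J{\o}rgensen and Thurston, the volumes of hyperbolic
3--manifolds form a closed, well ordered subset of $\RR$, whose limit
points are explained by Dehn filling \cite{thurston}. A cusped
manifold has a second natural volume, that of a maximal embedded
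horoball neighborhood of one of its cusps. It is natural to ask how
much of the J{\o}rgensen--Thurston picture holds for these \emph{cusp
volumes}.

The smallest cusp volumes have been studied intensively, because they
control both total volume and exceptional Dehn fillings
\cite{cao-meyerhoff, agol}. Gabai, Haraway, Meyerhoff, N.~Thurston and
Yarmola showed that the least one is $\sqrt3$, and found a finite list
of manifolds whose fillings account for all cusps of volume at most
$2.62$ \cite{ghmty}. Agol showed that a cusp of volume at most
$\pi-\epsilon$ forces an upper bound on the volume of the manifold. He
noted that $\pi$ may be replaced by an optimal constant $R$, which is
the infimum of the volumes of maximal rank two cusps in non-elementary
manifolds of infinite volume. He proved $\pi\le R\le 2\sqrt3$, and used
SnapPea to find an example giving $R<3.239$ \cite{agol}.

In this paper we describe the whole set of cusp volumes in terms of its
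limit points. All manifolds are complete and orientable. Let $\V_k$ be
the set of volumes of maximal cusps in finite volume hyperbolic
3--manifolds with at least $k$ cusps, where each cusp is expanded on
its own until it touches itself. Let $\V=\V_1$. For $X\subset\RR$, let
$X^{(1)}$ be the set of limit points of $X$, and let
$X^{(k+1)}=(X^{(k)})^{(1)}$.

\begin{theorem}\label{thm:cusp}
For every $k\ge1$,
$$\V^{(k)}=\V_{k+1}\cup[R,\infty).$$
Moreover $\V_4\subset[R,\infty)$, so $\V^{(3)}=[R,\infty)$. The cusp
volumes of one--cusped manifolds are dense in $\V\cup[R,\infty)$.
\end{theorem}

Thus $\V$ is neither closed nor well ordered. The J{\o}rgensen--Thurston
description of limit points is correct up to $R$, and fails on every
interval beyond it. Agol lists three--cusped link complements with a
cusp of volume at most $3$ \cite{agol}, so the second derived set is
strictly larger than the third.

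The same methods apply to the \emph{optimal Margulis number} $\mu(M)$,
the infimum of the lengths $L$ such that $M$ contains two non-commuting
loops of length at most $L$ with a common basepoint. Agol asked about
the distribution of these numbers below $\log3$ \cite{agol}. Shalen
proved that an upper bound on $\mu(M)$ smaller than $\log 3$ bounds the
volume of $M$ \cite{shalen}, and Goerner, Haraway, Hoffman and Trnkova
have recently studied their verified computation \cite{ghht}.

Let $\M$ be the set of optimal Margulis numbers of closed hyperbolic
3--manifolds, and for $k\ge0$ let $\M_k$ be the corresponding set for
finite volume manifolds with at least $k$ cusps. Let $S$ be the infimum
of $\mu$ over non-elementary manifolds of infinite volume. Then
$S\ge\log3$ \cite{culler-shalen, acs}, and $S\le\log(2+\sqrt3)$ by
Example \ref{ex:schottky}.

\begin{theorem}\label{thm:margulis}
The closure of $\M$ is $\M_0\cup[S,\infty)$. For every $k\ge1$,
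$$[S,\infty)\subset\M^{(k)}\subset\M_k\cup[S,\infty).$$
Moreover $\M_3\subset[S,\infty)$, so $\M^{(3)}=[S,\infty)$.
\end{theorem}

We do not determine the numerical values of $R$ and $S$.

Density theorems are known for several other invariants: cusp shapes,
by Nimershiem \cite{nimershiem} and by Dang and Purcell
\cite{dang-purcell}; the ratio of cusp volume to total volume, by Adams
\cite{adams}; and systoles, by Douba and Huang \cite{douba-huang}. To
our knowledge, density on a half line had not been established for
either invariant considered here.

The proofs have three parts. That small limit points come from extra
cusps follows from the compactness argument used by Agol and Shalen.
The converse needs more, since filling one cusp can leave the geometry
of another unchanged \cite{neumann-reid}. We show that for a cusp of
volume less than $R$ this would produce too many automorphisms of a
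lattice. Finally, for density, we realize every value above the
threshold along a path of structures on a compression body, and then
pass to finite volume using circle packings of Brooks \cite{brooks}.

\section{Background and preliminary material}\label{sec:prelim}

In this section we express both invariants in terms of Kleinian
groups, show that they behave well under limits, and state the results
from deformation theory that we will use.

A \emph{Kleinian group} will mean a discrete, torsion free, non-abelian
subgroup of $\PSL(2,\CC)$. It is a \emph{lattice} if it has finite
covolume. We use the upper half space model $\HH^3=\CC\times\RR^+$. A
lattice with $k$ cusps has first Betti number at least $k$, and so
needs at least $k$ generators.

\subsection{Isometric spheres and maximal cusps}

If $g\in\PSL(2,\CC)$ has lower left entry $y\ne0$, its isometric sphere
has Euclidean radius $r(g)=1/|y|$. The image under $g$ of the horoball
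of points above height $h$ is a Euclidean ball of diameter $r(g)^2/h$.

Suppose the stabilizer $\Gamma_\infty$ of $\infty$ in a Kleinian group
$\Gamma$ has rank two. It consists of translations, and we identify it
with a subgroup $\ZZ a+\ZZ b$ of $\CC$. Let $r(\Gamma)$ be the supremum
of $r(g)$ over $g\in\Gamma\setminus\Gamma_\infty$. By the
Shimizu--Leutbecher lemma, $r(\Gamma)$ is at most the length of any
nonzero translation in $\Gamma_\infty$. The maximal cusp is the image
of the horoball above height $r(\Gamma)$, so its volume is
\begin{equation}\label{eq:volume}
V(\Gamma)=\frac{\area(\CC/\Gamma_\infty)}{2\,r(\Gamma)^2}
=\frac{|\im(\bar ab)|}{2\,r(\Gamma)^2}.
\end{equation}

\begin{lemma}\label{lemma:compact}
Let $a,b$ be independent over $\RR$, let $\Lambda=\ZZ a+\ZZ b$, and
suppose $|a|+|b|\le L$ and $1/L\le r(g)\le L$. Then the double coset
$\Lambda g\Lambda$ meets a compact subset of $\PSL(2,\CC)$ depending
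only on $L$.
\end{lemma}

\begin{proof}
Multiply on both sides by translations so that $g(\infty)$ and
$g^{-1}(\infty)$ have modulus at most $L$. These two points and the
lower left entry determine $g$ continuously.
\end{proof}

In particular, $r(\Gamma)$ is attained by some $\gamma\in\Gamma$.

\begin{define}
Following \cite{agol}, we call $Q=\langle\Gamma_\infty,\gamma\rangle$
a \emph{bicuspid subgroup} of $\Gamma$. Note $V(Q)=V(\Gamma)$. After
conjugating, we have $r(\Gamma)=1$, and $Q$ is generated by
\begin{equation}\label{eq:normal}
\alpha=\begin{pmatrix}1&a\\0&1\end{pmatrix},\quad
\beta=\begin{pmatrix}1&b\\0&1\end{pmatrix},\quad
\gamma=\begin{pmatrix}c&-1\\1&0\end{pmatrix}.
\end{equation}
Replacing $\gamma$ by $\alpha^m\beta^n\gamma$ replaces $c$ by
$c+ma+nb$.
\end{define}

The next lemma is due to Jaco and Shalen \cite{jaco-shalen}; see also
\cite{agol}. We give a short argument covering both cases.

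\begin{lemma}\label{lemma:free}
Let $Q$ be a Kleinian group of infinite covolume which is either
bicuspid or generated by two elements. Let $E$ be $(\ZZ\times\ZZ)*\ZZ$
or $\ZZ*\ZZ$, respectively. Then the surjection $E\to Q$ given by the
generators is an isomorphism.
\end{lemma}

\begin{proof}
Let $N$ be a compact core of $\HH^3/Q$. In the bicuspid case, choose it
to have the cusp torus as a boundary component \cite{mccullough}. No
component of $\partial N$ is a sphere, and since $Q$ is non-abelian and
not a lattice, some component has genus at least two. So $\chi(N)<0$,
that is, $b_1(N)\ge b_2(N)+2$. With two generators, this forces
$b_1=2$ and $b_2=0$. In the bicuspid case the cusp torus is nonzero in
$H_2(N;\QQ)$, because it is not all of $\partial N$. This forces
$b_1=3$ and $b_2=1$.

In both cases $E\to Q$ is an isomorphism on rational $H_1$ and is onto
on rational $H_2$. By Stallings' theorem \cite{stallings}, its kernel
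lies in every term of the rational lower central series of $E$. Since
$E$ is residually torsion free nilpotent, the kernel is trivial.
\end{proof}

\subsection{Margulis numbers}

For $g,h\in\PSL(2,\CC)$, let
$$\delta(g,h)=\inf_{x\in\HH^3}\max\{d(x,gx),d(x,hx)\}.$$
This is invariant under simultaneous conjugation. The optimal Margulis
number $\mu(\Gamma)$ is the infimum of $\delta(g,h)$ over non-commuting
pairs in $\Gamma$.

Let $\epsilon>0$ be less than the Margulis constant. A point of $\HH^3$
is \emph{$\epsilon$--thick} for $\Gamma$ if every nontrivial element
moves it at least $\epsilon$.

\begin{lemma}\label{lemma:thick}
If non-commuting elements $g,h\in\Gamma$ each move $x$ at most $L$,
then $x$ is within distance $L$ of an $\epsilon$--thick point.
\end{lemma}

\begin{proof}
Otherwise $x$, $gx$ and $hx$ lie in one component of the set of points
that are not $\epsilon$--thick. Then $g$ and $h$ preserve this
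component, whose stabilizer is abelian by the Margulis lemma.
\end{proof}

\subsection{Geometric limits and Dehn filling}

Recall that $\Gamma_n$ converges \emph{geometrically} to $G$ if every
element of $G$ is a limit of elements $g_n\in\Gamma_n$, and every
accumulation point of such a sequence lies in $G$. Call a sequence of
Kleinian groups \emph{uniformly discrete} if some neighborhood of the
identity meets each of them trivially. A uniformly discrete sequence
has a subsequence converging geometrically to a discrete, torsion free
group. Conversely, a sequence with a discrete geometric limit is
uniformly discrete. In a uniformly discrete sequence, a limit of
non-commuting pairs does not commute, since the commutators stay away
from the identity.

We need two standard theorems. See \cite[Chapter 5]{thurston},
\cite[Chapter E]{benedetti-petronio} and \cite{neumann-zagier}.

\begin{theorem}[J{\o}rgensen, Thurston]\label{thm:jt}
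If lattices $\Gamma_n$ converge geometrically to a lattice $G$, then
for large $n$ the manifold $\HH^3/\Gamma_n$ is obtained from $\HH^3/G$
by Dehn filling a possibly empty set of cusps. Its volume is at most
that of $\HH^3/G$.
\end{theorem}

\begin{theorem}[Thurston]\label{thm:filling}
Let $G$ be a lattice, and let $T$ be one of its cusps, with shape
$\sigma\in\CC\setminus\RR$ in some basis. There are representations
$\rho_u\co G\to\PSL(2,\CC)$, depending holomorphically on $u$ in a disk
about $0$, with the following properties.
\begin{enumerate}
\item $\rho_0$ is the inclusion, the $\rho_u$ are not all conjugate,
and the peripheral subgroups of the other cusps remain parabolic.
\item For all but finitely many coprime pairs $(p,q)$ there is a
parameter
$$u_{p,q}=\frac{2\pi i}{p+q\sigma}\,(1+o(1))$$
at which $\rho_u$ is the holonomy of the complete structure on the
$(p,q)$ Dehn filling of $T$.
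\item The images of these holonomies converge geometrically to $G$ as
$|p|+|q|\to\infty$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lemma:continuity}
Suppose Kleinian groups $\Gamma_n$ converge geometrically to a Kleinian
group $G$.
\begin{enumerate}
\item If the stabilizers of $\infty$ have rank two, and bases of
$(\Gamma_n)_\infty$ converge to a basis of $G_\infty$, then
$V(\Gamma_n)\to V(G)$.
\item If all the groups are lattices, then $\mu(\Gamma_n)\to\mu(G)$.
\end{enumerate}
In particular, the optimal Margulis number and the volume of an
unfilled maximal cusp both converge in Theorem \ref{thm:filling}(3).
\end{lemma}

\begin{proof}
For (1), approximating an element of $G$ of largest radius gives
$\liminf r(\Gamma_n)\ge r(G)$. The numbers $r(\Gamma_n)$ are bounded
above by the Shimizu--Leutbecher lemma. By Lemma \ref{lemma:compact}
they are attained by elements in a fixed compact set, whose
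accumulation points lie in $G$. So $\limsup r(\Gamma_n)\le r(G)$. Now
use \eqref{eq:volume}.

For (2), approximating non-commuting pairs in $G$ gives
$\limsup\mu(\Gamma_n)\le\mu(G)$. Choose non-commuting
$g_n,h_n\in\Gamma_n$ moving a point $x_n$ at most $\mu(\Gamma_n)+1/n$.
Fix $o\in\HH^3$, and take $\epsilon$ so small that $o$ is
$\epsilon$--thick for every $\Gamma_n$. The thick parts of the
manifolds $\HH^3/\Gamma_n$ are connected, and have bounded volume by
Theorem \ref{thm:jt}, so they have bounded diameter. By Lemma
\ref{lemma:thick}, after conjugating each pair within $\Gamma_n$ we may
assume $x_n$ is bounded. Every accumulation point of $(g_n,h_n)$ is a
non-commuting pair in $G$, and hence $\mu(G)\le\liminf\mu(\Gamma_n)$.
\end{proof}

\subsection{Geometrically finite groups}

A geometrically finite group is \emph{minimally parabolic} if it has no
rank one cusps. For such a group $\Gamma$, with domain of discontinuity
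$\Omega$, the manifold $(\HH^3\cup\Omega)/\Gamma$ is the union of a
compact set and finitely many rank two cusps.

\begin{theorem}[Namazi--Souto \cite{namazi-souto}, Ohshika
\cite{ohshika}]\label{thm:density}
The inclusion of a finitely generated Kleinian group into $\PSL(2,\CC)$
is a limit of discrete faithful representations whose images are
geometrically finite and minimally parabolic.
\end{theorem}

A \emph{circle packing} for $\Gamma$ is a $\Gamma$--invariant, locally
finite family of closed round disks in $\Omega$ with disjoint
interiors, such that each complementary region in $\Omega$ is a
triangle bounded by three mutually tangent disks.

\begin{theorem}[Brooks \cite{brooks}; see also \cite{fps}]
\label{thm:brooks}
Let $\Gamma$ be geometrically finite and minimally parabolic, of
infinite covolume. For every $K>1$, there is a $K$--quasiconformal
conjugate of $\Gamma$ that admits a circle packing.
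\end{theorem}

\begin{lemma}\label{lemma:qc}
Let $f_n$ be $K_n$--quasiconformal maps fixing $0,1,\infty$ and
conjugating a Kleinian group $\Gamma$ to Kleinian groups $\Gamma_n$,
where $K_n\to1$. Then $\mu(\Gamma_n)\to\mu(\Gamma)$. If $\Gamma_\infty$
has rank two, then also $V(\Gamma_n)\to V(\Gamma)$.
\end{lemma}

\begin{proof}
A $K$--quasiconformal conjugacy extends to an equivariant
$K^{3/2}$--bilipschitz map of $\HH^3$ \cite[Appendix B]{mcmullen}. This
gives the first claim. For the second, $f_n$ tends to the identity
uniformly on the sphere. If $g_n\in\Gamma$ and $f_ng_nf_n^{-1}$
converges along a subsequence, then so does $g_n$, to the same limit,
which therefore lies in $\Gamma$. So $\Gamma_n\to\Gamma$ geometrically,
and Lemma \ref{lemma:continuity}(1) applies.
\end{proof}

\section{Limit points below the thresholds}\label{sec:small}

In this section we study $\V\cap[0,R)$ and $\M_0\cap[0,S)$. By the
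definitions of $R$ and $S$, a Kleinian group with $V<R$ or $\mu<S$ is
a lattice.

\subsection{Limit points have extra cusps}

\begin{lemma}\label{lemma:few}
We have $\V_4\subset[R,\infty)$ and $\M_3\subset[S,\infty)$.
\end{lemma}

\begin{proof}
If $V(\Gamma)<R$, then a bicuspid subgroup is a lattice with three
generators. It has at most three cusps, and so the same is true of
$\Gamma$. If $\mu(\Gamma)<S$, then a non-commuting pair with $\delta<S$
generates a lattice with at most two cusps.
\end{proof}

The following proof is a version of the argument of
\cite[Theorem 3.2]{agol}.

\begin{prop}\label{prop:limit}
Every limit point of $\V_k$ less than $R$ lies in $\V_{k+1}$. Every
limit point of $\M_k$ less than $S$ lies in $\M_{k+1}$.
\end{prop}

\begin{proof}
Let $\Gamma_n$ be lattices with at least $k$ cusps such that the
numbers $V(\Gamma_n)$ are distinct and tend to $v<R$. Normalize as in
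\eqref{eq:normal}, with $a_n,b_n$ a reduced basis and
$|c_n|\le|a_n|+|b_n|$. Then $1\le|a_n|\le|b_n|$, and
$V(\Gamma_n)\ge\sqrt3\,|a_n||b_n|/4$. So after passing to a
subsequence, $(a_n,b_n,c_n)$ converges to $(a,b,c)$, with $a$ and $b$
independent over $\RR$.

Each element of $\Gamma_n$ either is a translation in
$\ZZ a_n+\ZZ b_n$ or has lower left entry of modulus at least $1$.
Hence the sequence is uniformly discrete, and we may assume it has a
geometric limit $G$. The same alternative holds in $G$, with
$\ZZ a+\ZZ b$, and $G$ contains the three matrices \eqref{eq:normal}.
So $G$ is Kleinian, $G_\infty=\ZZ a+\ZZ b$ and $r(G)=1$. Thus
$V(G)=v<R$, and $G$ is a lattice.

By Theorem \ref{thm:jt}, $\HH^3/\Gamma_n$ is eventually a Dehn filling
of $\HH^3/G$. If no cusp is filled, the two are isometric, so
$V(\Gamma_n)$ is one of the finitely many cusp volumes of $G$. This can
happen for only finitely many $n$. So $G$ has more than $k$ cusps.

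Now suppose instead that the numbers $\mu(\Gamma_n)$ are distinct and
tend to $m<S$. Choose non-commuting $g_n,h_n$ moving a point $x_n$ at
most $\mu(\Gamma_n)+1/n$. By Lemma \ref{lemma:thick}, we may conjugate
so that a fixed point $o$ is $\epsilon$--thick for all $\Gamma_n$ and
$x_n$ is bounded. Along a subsequence, $\Gamma_n$ has a discrete
geometric limit $G$, and $(g_n,h_n)$ tends to a non-commuting pair in
$G$ with $\delta\le m$. So $G$ is a lattice, and $\mu(G)=m$ by Lemma
\ref{lemma:continuity}(2). As before, Theorem \ref{thm:jt} shows that
$G$ has more than $k$ cusps.
\end{proof}

\subsection{Extra cusps give limit points}

For the converse we must show that Dehn filling really changes the
volume of a small cusp. The key point is that a bicuspid lattice cannot
be deformed by varying $c$ alone.

\begin{lemma}\label{lemma:no-line}
Let $Q$ be a lattice generated by the matrices \eqref{eq:normal}, and
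let $\gamma_z$ be obtained from $\gamma$ by replacing $c$ with $z$.
There are only finitely many $z\in\CC$ for which
$(\alpha,\beta,\gamma)\mapsto(\alpha,\beta,\gamma_z)$ extends to a
homomorphism $Q\to\PSL(2,\CC)$.
\end{lemma}

\begin{proof}
Suppose there are infinitely many. For any relator $w$ of $Q$, the
matrix $w(\alpha,\beta,\gamma_z)$ has entries polynomial in $z$, and
equals $\pm I$ for infinitely many $z$. So it is constant, and we obtain
a homomorphism for every $z$.

Take $z=c+na$ with $n\in\ZZ$, so that $\gamma_z=\alpha^n\gamma$. The
homomorphism then maps $Q$ onto itself. Finitely generated linear
groups are Hopfian, so it is an automorphism. By Mostow--Prasad
rigidity it is induced by an isometry of $\HH^3$, and so preserves the
modulus of the trace. This gives $|c+na|=|c|$ for all $n$, which is
impossible.
\end{proof}

\begin{prop}\label{prop:converse}
Let $k\ge1$, and let $v\in\V_{k+1}$ with $v<R$. Then $v$ is the limit
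of a strictly increasing sequence in $\V_k$.
\end{prop}

\begin{proof}
Take a lattice with at least $k+1$ cusps and a maximal cusp of volume
$v$ at $\infty$. Since $v<R$, a bicuspid subgroup $Q$ is also a lattice
with at least $k+1$ cusps, and $V(Q)=v$. Normalize $Q$ as in
\eqref{eq:normal}, with $\im(b/a)>0$. Apply Theorem \ref{thm:filling}
to a cusp of $Q$ other than the one at $\infty$.

The elements $\rho_u(\alpha)$ and $\rho_u(\beta)$ are parabolic, with a
common fixed point that depends holomorphically on $u$. Conjugate so
that this point is $\infty$, its preimage under $\rho_u(\gamma)$ is
$0$, and the lower left entry of $\rho_u(\gamma)$ is $1$. Then for
small $u$ the generators are again of the form \eqref{eq:normal}, with
holomorphic parameters $a(u),b(u),c(u)$. Put $\tau=b/a$ and
$$\phi(u)=\log\Bigl(\tfrac12|a(u)|^2\,\im\tau(u)\Bigr).$$
This function is real analytic, $\phi(0)=\log v$, and
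$$\Delta\phi=-\frac{|\tau'|^2}{(\im\tau)^2}\le0.$$

We claim $\phi$ is not constant. If it were, then $\tau$ would be
constant, hence so would $|a|$, and hence so would $a$ and $b$. Since
the $\rho_u$ are not all conjugate, $c(u)$ would take infinitely many
values. This contradicts Lemma \ref{lemma:no-line}.

Let $P$ be the nonzero homogeneous term of lowest degree $d$ in the
Taylor series of $\phi-\phi(0)$. It is the limit of the superharmonic
functions $t^{-d}(\phi(tu)-\phi(0))$ as $t\to0^+$, so it is
superharmonic. Since $P(0)=0$ and $P$ is not constant, the minimum
principle shows that $P$ is negative somewhere. Therefore
$\phi<\phi(0)$ on a small open sector with vertex $0$.

The directions of $p+q\sigma$, for coprime $(p,q)$, are dense in the
circle. So infinitely many of the parameters $u_{p,q}$ lie in this
sector. Let $Q_{p,q}$ be the corresponding lattices. Each has at least
$k$ cusps, and contains an element whose isometric sphere has radius
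$1$. By \eqref{eq:volume},
$$V(Q_{p,q})\le e^{\phi(u_{p,q})}<v.$$
By Lemma \ref{lemma:continuity}, $V(Q_{p,q})\to v$. Pass to a strictly
increasing subsequence.
\end{proof}

\section{Paths of structures on compression bodies}\label{sec:paths}

We now turn to values above the thresholds, and first realize them in
infinite volume. Let $C$ be the compression body obtained by attaching
a 1--handle to one boundary component of $T^2\times[0,1]$. It is the
only compact, orientable, irreducible 3--manifold with fundamental
group $(\ZZ\times\ZZ)*\ZZ$. The genus two handlebody plays the same
role for $\ZZ*\ZZ$. We begin with structures on these two manifolds for
which the invariants are large.

\begin{example}\label{ex:ford}
In \eqref{eq:normal}, take $c=3$, $a=L$ and $b=iL$, with $L>6$. The
isometric spheres of $\gamma^{\pm1}$ and their translates are disjoint
unit hemispheres. Lackenby and Purcell show that the resulting group is
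a minimally parabolic, geometrically finite uniformization of $C$, and
that these hemispheres cut out its Ford domain \cite[Section 2]{lp}. No
isometric sphere can rise above the faces of the Ford domain, so $r=1$
and $V=L^2/2$.
\end{example}

\begin{example}\label{ex:schottky}
Take four rays from a point $o\in\HH^3$, pointing to the vertices of a
regular tetrahedron centered at $o$, and the planes orthogonal to them
at distance $t$ from $o$. If $\tanh t>1/\sqrt3$, these planes have
disjoint closures. Pairing them by isometries that match the feet of
the rays gives a rank two Schottky group whose generators move $o$ by
$2t$. Letting $\tanh t$ decrease to $1/\sqrt3$ gives
$S\le\log(2+\sqrt3)$.

On the other hand, every closed geodesic in the quotient contains an
arc joining two of the planes. So the least translation length, and
with it $\mu$, tends to infinity with $t$.
\end{example}

\begin{prop}\label{prop:path}
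For every $v>R$ there is a minimally parabolic, geometrically finite
group $\Gamma$ of infinite covolume with $V(\Gamma)=v$. For every $m>S$
there is such a group with $\mu(\Gamma)=m$.
\end{prop}

\begin{proof}
By the definition of $R$, there is a bicuspid group $Q$ of infinite
covolume with $V(Q)<v$. By Lemma \ref{lemma:free}, it is the free
product of $\langle\alpha,\beta\rangle$ and $\langle\gamma\rangle$. Let
$\rho_n$ be the representations given by Theorem \ref{thm:density},
conjugated slightly so that $\rho_n\langle\alpha,\beta\rangle$ fixes
$\infty$. This subgroup is maximal abelian, so it is the whole
stabilizer. Since $r(\rho_n(Q))\ge r(\rho_n(\gamma))\to r(Q)$, equation
\eqref{eq:volume} gives $\limsup V(\rho_n(Q))\le V(Q)$. So some
$\Gamma_0=\rho_n(Q)$ is a minimally parabolic, geometrically finite
uniformization of $C$ with $V(\Gamma_0)<v$. Example \ref{ex:ford} gives
another, $\Gamma_1$, with $V(\Gamma_1)>v$.

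By Marden's isomorphism theorem \cite{marden}, two minimally parabolic,
geometrically finite uniformizations of the same oriented manifold are
quasiconformally conjugate. So after replacing $\Gamma_1$ by its mirror
image if necessary, there is a quasiconformal conjugacy from $\Gamma_0$
to $\Gamma_1$. As $C$ has only one torus boundary component, we may
assume it fixes $\infty$. Let $\nu$ be its Beltrami coefficient. For
$t\in[0,1]$, let $f_t$ be the solution of the Beltrami equation for
$t\nu$ that fixes $0,1,\infty$. The groups $f_t\Gamma_0f_t^{-1}$ form a
path of minimally parabolic, geometrically finite uniformizations of
$C$, ending at a conjugate of $\Gamma_1$. By Lemma \ref{lemma:qc}, $V$
is continuous along this path, so it takes the value $v$.

For $m>S$, there is a non-commuting pair $g,h$ with $\delta(g,h)<m$
that generates a Kleinian group of infinite covolume. This group is
free, by Lemma \ref{lemma:free}. The condition $\delta<m$ is open, so
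Theorem \ref{thm:density} gives a rank two Schottky group with $\mu<m$.
Example \ref{ex:schottky} gives one with $\mu>m$. Join them by a path
as above, and apply Lemma \ref{lemma:qc}.
\end{proof}

\section{From infinite volume to finite volume}\label{sec:finite}

In this section we embed the groups of Proposition \ref{prop:path},
after a small deformation, in lattices. An arbitrary such lattice may
have a much smaller cusp volume or Margulis number. We recover the
original value in a finite cover.

\subsection{Lattices from circle packings}

The reflection construction below is due to Brooks \cite{brooks}. The
torsion free subgroup corresponds to the doubling used by Fuchs,
Purcell and Stewart \cite{fps}.

\begin{lemma}\label{lemma:retract}
Let $\Gamma$ be a minimally parabolic, geometrically finite group of
infinite covolume that admits a circle packing. Then there is a lattice
$G$ containing $\Gamma$, and a homomorphism $\pi\co G\to\Gamma$ which
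is the identity on $\Gamma$.
\end{lemma}

\begin{proof}
Color the disks of the packing white. Each complementary triangle lies
in a round disk whose boundary passes through its three vertices. Color
these disks black. A black disk is covered by its triangle and the
three adjacent white disks, and its boundary is orthogonal to theirs.
Within a white disk, the black disks cut off hyperbolic half planes
over boundary arcs with disjoint interiors. Hence the black disks lie
in $\Omega$ and have disjoint interiors.

Let $\Pi\subset\HH^3$ be the complement of the open half spaces over
all the disks. There are finitely many $\Gamma$--orbits of disks, and
$\Gamma$ acts properly discontinuously on $\HH^3\cup\Omega$. So $\Pi$
is a locally finite, $\Gamma$--invariant convex polyhedron. Faces of
the same color are disjoint, and faces of different colors that meet do
so at right angles. The closure of $\Pi$ meets $\Omega$ only at the
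points of tangency of the packing. These form finitely many orbits, and
each is an ideal vertex of $\Pi$ with rectangular link. Since
$(\HH^3\cup\Omega)/\Gamma$ is compact outside its rank two cusps,
$\Pi/\Gamma$ has finite volume.

By the Poincar\'e polyhedron theorem, the reflections in the faces of
$\Pi$ generate a discrete right-angled Coxeter group $W$ with
fundamental domain $\Pi$. The group $\Gamma$ normalizes $W$ and meets
it trivially. So $W\rtimes\Gamma$ is discrete, with covolume equal to
the volume of $\Pi/\Gamma$.

Map $W$ onto $(\ZZ/2)^2$ by sending white reflections to $(1,0)$ and
black reflections to $(0,1)$. The kernel $W_0$ preserves orientation
and is normalized by $\Gamma$. A nontrivial element of finite order in
$W$ is conjugate to a face reflection, or to the product of a white and
a black one, so $W_0$ is torsion free. Take $G=W_0\rtimes\Gamma$, with
$\pi$ the projection.
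\end{proof}

\subsection{Recovering the invariants in a cover}

It is well known that retracts of residually finite groups are
separable; see \cite{long-reid}. This is enough for cusp volumes. For
Margulis numbers we must exclude whole conjugacy classes of pairs,
which we do using traces.

\begin{prop}\label{prop:cover}
Let $\Gamma$ be a Kleinian group contained in a lattice $G$, and let
$\pi\co G\to\Gamma$ be a homomorphism which is the identity on
$\Gamma$.
\begin{enumerate}
\item If $\Gamma_\infty$ has rank two, some finite index subgroup $H$
of $G$ has $V(H)=V(\Gamma)$.
\item Some finite index subgroup $H$ of $G$ has $\mu(H)=\mu(\Gamma)$.
\end{enumerate}
\end{prop}

\begin{proof}
Lift $G$ to $\SL(2,\CC)$ \cite{culler}. Its entries generate a finitely
generated ring $A\subset\CC$. Given finitely many nonzero elements of
$A$, there is a maximal ideal $J$ not containing their product, and
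$A/J$ is finite. For such an ideal, put
$$H_J=\{g\in G: g\equiv\pi(g)\bmod J\}.$$
This is the set on which two homomorphisms from $G$ to the finite group
$\SL(2,A/J)$ agree. So it is a subgroup of finite index, and it
contains $\Gamma$.

For (1), let $X$ consist of the elements of
$G_\infty\setminus\Gamma_\infty$, together with the elements
$g\in G\setminus G_\infty$ with $r(g)>r(\Gamma)$. Then $X$ is disjoint
from $\Gamma$. Since $\Gamma_\infty$ has finite index in $G_\infty$,
and $r(g)\le r(G)$, Lemma \ref{lemma:compact} and discreteness show
that $X$ is a finite union of double cosets
$\Gamma_\infty g_i\Gamma_\infty$. Each matrix $g_i-\pi(g_i)$ has a
nonzero entry. Choose $J$ to contain none of these entries. Then $H_J$
contains no $g_i$, and so misses $X$. Hence
$(H_J)_\infty=\Gamma_\infty$ and $r(H_J)=r(\Gamma)$, as required.

For (2), call a non-commuting pair $(g,h)$ in $G$ \emph{short} if
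$\delta(g,h)<\mu(\Gamma)$. The thick part of $\HH^3/G$ is compact. So
by Lemma \ref{lemma:thick} and discreteness, there are finitely many
short pairs up to simultaneous conjugation in $G$. Define
$$D(g,h)=(\tr g,\ \tr h,\ \tr gh)-
(\tr\pi(g),\ \tr\pi(h),\ \tr\pi(gh))\in A^3.$$
This vector is also invariant under simultaneous conjugation in $G$.

We claim $D(g,h)\ne0$ for every short pair. Non-commuting elements of a
Kleinian group have no common fixed point at infinity, so the pair
$(g,h)$ is irreducible. Such a pair is determined up to conjugation in
$\SL(2,\CC)$ by the traces of $g$, $h$ and $gh$. If $D(g,h)=0$, then
$(\pi(g),\pi(h))$ is therefore a non-commuting pair in $\Gamma$ with
$\delta(\pi(g),\pi(h))=\delta(g,h)<\mu(\Gamma)$. This is a
contradiction.

Choose $J$ so that none of these finitely many vectors vanishes modulo
$J$. If $g,h\in H_J$, then $D(g,h)\equiv0\bmod J$. So $H_J$ contains no
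short pair, and $\mu(H_J)\ge\mu(\Gamma)$. The reverse inequality holds
because $H_J$ contains $\Gamma$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:cusp}]
Let $v>R$, and take $\Gamma$ with $V(\Gamma)=v$ from Proposition
\ref{prop:path}. By Theorem \ref{thm:brooks} and Lemma \ref{lemma:qc},
there are quasiconformal conjugates $\Gamma'$ admitting circle
packings, with $V(\Gamma')$ arbitrarily close to $v$. By Lemma
\ref{lemma:retract} and Proposition \ref{prop:cover}(1),
$V(\Gamma')\in\V$. So $\V$ meets every open interval in $[R,\infty)$,
and every derived set $\V^{(k)}$ contains this half line.

By Propositions \ref{prop:limit} and \ref{prop:converse}, the limit
points of $\V_k$ below $R$ are exactly the points of $\V_{k+1}$ below
$R$. By induction, $\V^{(k)}$ and $\V_{k+1}$ agree below $R$. This
proves the formula for $\V^{(k)}$, and Lemma \ref{lemma:few} gives the
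second claim.

Finally, given a cusp of a lattice, fill the other cusps one at a time
along long slopes. By Theorem \ref{thm:filling} and Lemma
\ref{lemma:continuity}, this changes the cusp volume arbitrarily
little. So the cusp volumes of one--cusped manifolds are dense in $\V$,
and hence in its closure $\V\cup[R,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:margulis}]
The first paragraph of the previous proof, with Proposition
\ref{prop:cover}(2) in place of (1), shows that $\M_0$ meets every open
interval in $[S,\infty)$. Filling all cusps along long slopes shows
that $\M$ is dense in $\M_0$. So every $\M^{(k)}$ contains
$[S,\infty)$. By Proposition \ref{prop:limit} and induction, the points
of $\M^{(k)}$ below $S$ lie in $\M_k$. In particular the closure of
$\M$ is $\M_0\cup[S,\infty)$. The last claim follows from Lemma
\ref{lemma:few}.
\end{proof}

\subsection{Questions}

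Proposition \ref{prop:converse} shows that every limit point of $\V$
below $R$ is approached from below, just as for total volume. It does
not exclude approach from above.

\begin{question}
What is the supremum of the numbers $v$ for which $\V\cap[0,v)$ is well
ordered?
\end{question}

By Theorem \ref{thm:cusp}, it is at most $R$. For Margulis numbers we
have no analogue of Proposition \ref{prop:converse}, and so Theorem
\ref{thm:margulis} gives only an upper bound on the first two derived
sets below $S$.

\begin{question}
Is $\M^{(k)}=\M_k\cup[S,\infty)$ for $k=1$ and $k=2$?
\end{question}

\end{document}
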